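\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sm}{\mathsf m}
\begin{document}

\title{The threefold way for bulk spectral correlations of non-Hermitian random matrices in all 38 symmetry classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Non-Hermitian matrices fall into 38 symmetry classes. Hamazaki, Kawabata, Kura and Ueda conjectured that only three kinds of local eigenvalue statistics occur among them at generic points of the bulk. We prove this for matrices with independent entries having finite moments, in all 38 classes (with balanced signatures) and for more general finite groups of symmetries. The limit depends only on whether the ensemble has a transposition symmetry, and on its sign. All its correlation functions are given by an exact formula. The main step shows that any symmetry which moves the point of observation can be broken without affecting the statistics there.
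\end{abstract}

\section{Introduction}

Dyson \cite{Dyson} showed that symmetry sorts Hermitian random matrices into three classes, $\beta=1,2,4$, each with its own spectral correlations. Soon afterwards Ginibre \cite{Gin} solved the simplest non-Hermitian model. Let $G_0$ be an $n\times n$ matrix of independent complex Gaussian entries of variance $1/n$. Its eigenvalues fill the unit disc, and on the scale $n^{-1/2}$ their correlation functions tend to
\begin{equation}\label{gin}
\rho_k=\det\Big[\pi^{-1}e^{\zeta_i\bar\zeta_j-|\zeta_i|^2/2-|\zeta_j|^2/2}\Big]_{i,j\le k}.
\end{equation}

What becomes of (\ref{gin}) when symmetries are imposed? Other symmetry classes and non-Hermitian ensembles are the two directions named by Fyodorov and Strahov \cite{FS} at the end of their work on $\beta=2$. Taken together they lead to 38 classes \cite{BL,KSUS}. On numerical evidence, Hamazaki, Kawabata, Kura and Ueda \cite{HKKU} conjectured that these show only three bulk statistics: those of general complex matrices (class A), complex symmetric matrices (AI$^\dagger$) and complex self-dual matrices (AII$^\dagger$).

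The limit (\ref{gin}) is known away from the real axis for the real and quaternion Ginibre ensembles \cite{BS,AKMP}. For independent complex or real entries it was proved by Tao and Vu \cite{TV} with four matching moments, and in general by Maltsev and Osman \cite{MO}, Dubova and Yang \cite{DY} and Osman \cite{Osman}. For the Gaussian classes AI$^\dagger$ and AII$^\dagger$, averages of characteristic polynomials were found in \cite{AAKP,For}. The density in AI$^\dagger$ was found in \cite{AFS}, and pair correlations were obtained by the replica method in \cite{CXLR}.

Here we prove the conjecture for all the classes. Fix $p$ and let $n=pL$, $L\to\infty$. A {\it symmetry} is a map
\[
g(X)=\omega\,uX^{\#}u^*,\qquad |\omega|=1,\quad u\in 1_L\otimes U(p),\quad X^\#\in\{X,\,X^*,\,X^\top,\,\bar X\}.
\]
It acts on scalars by $gz=\omega z$ or $\omega\bar z$. Let $\Gamma$ be a fixed finite group of symmetries such that
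\begin{itemize}
\item[(i)] no $g\ne1$ has the form $X\mapsto uXu^*$;
\item[(ii)] $\tr u=0$ for every $g\neq1$ of type $X$ or $X^*$.
\end{itemize}
Condition (i) means that conserved quantum numbers have been separated. Condition (ii) means that chiralities and pseudo-Hermitian metrics have balanced signature; it excludes, for instance, Hermitian matrices. The 38 classes correspond to $\omega=\pm1$. Each has a realisation obeying (i) and (ii) with $p\le8$: take the regular representation twisted by the signs defining the class, in which $u$ has zero diagonal for $g\ne1$.

The Gaussian ensemble of class $\Gamma$ is $G^\Gamma=|\Gamma|^{-1/2}\sum_g g(G_0)$. We call $X$ a {\it Wigner matrix of class} $\Gamma$ if the following hold.
\begin{itemize}
\item $g(X)=X$ for all $g\in\Gamma$.
\item The pairs of $p\times p$ blocks $(X_{ij},X_{ji})$, $i\le j$, are independent and centred, and $\E\|\sqrt nX_{ij}\|^l\le C_l$ for all $i,j,l$.
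\item For $i<j$ these pairs have the same real covariance as in $G^\Gamma$.
\end{itemize}

Let $\Gamma_0$ be the subgroup fixing all scalars. If it is trivial, put $\varepsilon=0$. Otherwise, by (i), it has one nontrivial element $X\mapsto uX^\top u^*$, and we put $\varepsilon=u\bar u=\pm1$. For $\varepsilon=-1$ all eigenvalues are double and we set $d=2$. In the other cases $d=1$.

\begin{theorem}\label{main}
There are three distinct point processes $\Xi^0,\Xi^{1},\Xi^{-1}$ with the following property. Let $X$ be a Wigner matrix of any class $\Gamma$, with eigenvalues $z_1,\dots,z_n$. Let $|z_0|<1$ and $gz_0\ne z_0$ for all $g\in\Gamma\setminus\Gamma_0$. Then
\[
\Xi_n=\frac1d\sum_{j=1}^n\delta_{\sqrt n(z_j-z_0)}\ \longrightarrow\ \Xi^{\varepsilon}\quad\text{in distribution.}
\]
The correlation functions of $\Xi^0$ are (\ref{gin}). Those of $\Xi^{\pm1}$ are given by (\ref{formula}) below.
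\end{theorem}
In the 38 classes, the condition on $z_0$ holds at every point of the open disc off the two axes.

To state the formula, let $\varepsilon=\pm1$ and $m=dk$. Write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. Let $\cS_m$ be the space of complex $m\times m$ matrices with $S^\top=\varepsilon S$. Its dimension is $D=m(m+\varepsilon)/2$, and we normalise Lebesgue measure by $\int e^{-\|S\|_F^2/2}dS=1$. For $\varepsilon=1$ let $\mathcal Q$ be the quaternion $m\times m$ matrices in their $2m\times2m$ complex form. For $\varepsilon=-1$ let it be the real $2m\times2m$ matrices. Its unitary elements form a group $\mathbb U$, with Haar probability $dU$. For $Q\in\mathcal Q$ and $C_1,\dots,C_m\in\cS_l$, where $d$ divides $l$, put
\begin{equation}\label{P}
P(Q;C_j)=\det\begin{pmatrix}C&Q\otimes1_l\\-Q^*\otimes1_l&C^*\end{pmatrix}^{1/2},\qquad C=\bigoplus_j1_2\otimes C_j .
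\end{equation}
This is a Pfaffian, whose sign we fix by $P(0;C_j)=\prod|\det C_j|^2$. For $S,R\in\cS_m$ let $T=S^{-1}R$. Its eigenvalues $\zeta_1,\dots,\zeta_m$ consist of $k$ values repeated $d$ times, and a symmetric test function $f$ is evaluated at these $k$ values. With $K_j=(T-\zeta_j)S^{-1}$ and $Z=\diag(\zeta_j)\otimes1_2$,
\begin{equation}\label{formula}
\begin{split}
\frac1{k!}\int f\rho_k&=\prod_{j=1}^m\frac{(j-1)!}{(2j-d)!}\int dS\,dR\;f\;e^{-\frac12\|S\|_F^2-\|T\|_F^2}\,\mathcal F,\\
\mathcal F&=\int_{\mathbb U}dU\,e^{\frac12\tr ZUZ^*U^*}P(U;K_j).
\end{split}
\end{equation}
In the simplest case $k=1$ we have $K_j=0$ and $P=1$, which gives $\rho_1=1/(d\pi)$.

The proofs for real matrices in \cite{DY,Osman} rest on a partial Schur decomposition made for that class. We need no calculation of this kind outside A, AI$^\dagger$ and AII$^\dagger$. A symmetry $g\notin\Gamma_0$ affects the statistics at $z_0$ only through overlaps between singular vectors of $X-z_0$ and of $X-gz_0$. We show that these are small enough for a Gaussian term breaking all such symmetries to be added at no cost. For the resulting three ensembles we extend the method of \cite{MO}, in a Kac--Rice form like that used for one eigenvalue in \cite{Fy,AFS}.

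Section 2 expresses correlation functions through products of characteristic polynomials, and section 3 derives (\ref{formula}). Section 4 constructs the limiting processes, distinguishes them, and bounds the least singular value. Section 5 estimates the overlaps, and section 6 proves the theorem.

\section{Correlation functions as averages of products of characteristic polynomials}

Let $\varepsilon=\pm1$, and let $G\in\cS_n$ have density proportional to $e^{-n\|G\|_F^2/2}$. Write $\mathcal Z=\det$ if $d=1$ and $\mathcal Z=\operatorname{Pf}$ if $d=2$. For $A,B\in\cS_n$ with $B$ invertible, we study the roots of
\[
\mathcal Z(M-\lambda B)=0,\qquad M=A+G.
\]
For $\varepsilon=0$ we let $\cS_n$ be all matrices and $G=G_0$. That case is treated at the end of section 3.

Almost surely the roots are simple, and the corresponding kernels are $d$-dimensional and orthogonal for the bilinear form $B$. Hence sets of $k$ roots correspond bijectively to $m$-dimensional subspaces that are invariant under $B^{-1}M$ and nondegenerate for $B$.

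Let the columns of $V$ be an orthonormal basis of a subspace, and let $(V,V_\perp)$ be unitary. Denote by $M_{ab}$ the blocks of $(V,V_\perp)^\top M(V,V_\perp)$, and similarly for $B$. Put $S=B_{11}$, $R=M_{11}$, $T=S^{-1}R$. Invariance means $MV=BVT$, that is, $M_{21}-B_{21}T=0$. At a solution, the variation of the left side under $V\to V+V_\perp\xi$ is
\[
(M_{22}-B_{21}S^{-1}M_{12})\xi-(B_{22}-B_{21}S^{-1}B_{12})\xi T .
\]
Here $M_{12}=T^\top B_{12}$ and $S^{-1}T^\top=TS^{-1}$. So if $\lambda_j$ are the eigenvalues of $T$ and $K_j=(T-\lambda_j)S^{-1}$, this map has determinant $\prod_{j=1}^m\det(G_{22}+C_j)$, where
\[
C_j=V_\perp^\top(A-\lambda_jB-BVK_jV^\top B)V_\perp .
\]

Integration over the Grassmannian is $c_m\int dV\,\delta(V^*V-1)$ over $\mathbb C^{n\times m}$, where $c_m=\pi^{-m(m+1)/2}\prod_{j\le m}(j-1)!$ and $\delta$ refers to the entries on and above the diagonal. We insert the Gaussian density of $(G_{11},G_{21})$ in the Kac--Rice (area) formula. For the sum over sets of $k$ roots this gives
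\begin{equation}\label{KR}
\E\sum f=c_mn^D(\pi/n)^{m^2}\int dS\,dR\;f\int\nu(dV)\,\mathcal D,\qquad
\mathcal D=\E\prod_{j=1}^m|\det(G_{22}+C_j)|^2,
\end{equation}
\[
\nu(dV)=\Big(\frac n\pi\Big)^{mn}e^{-n\|AV-BVT\|_F^2+\frac n2\|V^\top AV-R\|_F^2}\,\delta(V^*V-1)\,\delta(V^\top BV-S)\,dV .
\]

The average $\mathcal D$ obeys a duality of the kind found in \cite{AAKP,For}:
\begin{equation}\label{dual}
\mathcal D=\E_Q\,P(Q;C_j),\qquad Q\in\mathcal Q\text{ with density }(n/2\pi)^{2m^2}e^{-n\|Q\|_F^2/2}.
\end{equation}
To prove it, let $\Omega_0=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ for $\varepsilon=1$ and $\Omega_0=1_2$ for $\varepsilon=-1$. Put $\Omega=1_m\otimes\Omega_0$, so that $\mathcal Q=\{\bar Q=\Omega Q\Omega^\top\}$. Let $N=\bigoplus_j\Omega_0\otimes(G_{22}+C_j)$. Up to a fixed sign, the product in $\mathcal D$ is the Grassmann integral of $\exp(\frac12\psi^\top N\psi-\frac12\chi^\top\bar N\chi)$. Averaging over $G_{22}$ produces
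\[
\exp\Big(\frac1{2n}\sum\Omega_{ab}\Omega_{ce}\mu_{ac}\mu_{be}\Big)=\E_Q\exp\Big(\sum Q_{ac}\mu_{ac}\Big),\qquad \mu_{ac}=\sum_i\psi_{ai}\chi_{ci},
\]
because $\E Q_{ac}Q_{be}=\Omega_{ab}\Omega_{ce}/n$. The remaining Grassmann integral is the Pfaffian (\ref{P}).

This representation also shows that, as a function of the $K_j$, $P$ is a linear combination of products over $j$ of a sub-Pfaffian of $\Omega_0\otimes K_j$ and the conjugate of another. Such functions form a finite-dimensional space, so each of them satisfies
\begin{equation}\label{W}
|F(K)|\le C\,\mathcal W\sup_{\|K_j'\|\le1}|F(K')|,\qquad \mathcal W=\prod_{j=1}^m\det(1+K_j^*K_j).
\end{equation}
The weight $\mathcal W$ is locally integrable:
\begin{equation}\label{int}
\int_{\|S\|,\|T\|\le a}\mathcal W\,dS\,dR=Ca^{6D}<\infty .
\end{equation}
By scaling it suffices to take $a=1$. Apply (\ref{KR}) with $n=2m$, $A=0$, $f=1$, and average over a Gaussian $B$. The left side is $\binom{2k}k$. On the right, restrict to $\|S\|,\|T\|,\|B_{22}\|\le1$ and $\|B_{21}-1\|\le\frac12$, where the Gaussian weights are bounded below. For polynomials of bounded degree, the norm of a product is at least a constant times the product of the norms. The polynomial $G_{22}\mapsto\det(G_{22}+C_j)$ has norm at least $c\det(1+K_j^*K_j)^{1/2}$. Indeed, by the Takagi or Youla normal form, some unitary $O\in\cS_m$ has $|\det(O+K_j)|=\det(1+|K_j|)$. Thus $\mathcal D\ge c\mathcal W$, which proves (\ref{int}).

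\section{Derivation of the formula for $\rho_k$}

Let $\av\cdot$ denote the normalised trace. As in \cite{MO}, put $H=(A^*A+\eta^2)^{-1}$, $\tilde H=(AA^*+\eta^2)^{-1}$ and
\[
\alpha=\eta^2\av{\tilde HBHB^*},\quad b=\av{H^2A^*B},\quad\gamma=\av{H^2},\quad\sigma=\alpha+|b|^2/\gamma .
\]

\begin{proposition}\label{pencil}
Let $\varepsilon\in\{0,\pm1\}$, and let $\delta>0$ be small in terms of $k$. Suppose that $\|A\|,\|B\|\le n^\delta$, that $\av{BB^*}\ge n^{-\delta}$, and that $\av H=1$ for some $\eta\ge n^{-\delta}$. Then for symmetric $f$ with $|f|\le1$, supported in a fixed compact set, the sum over sets of $k$ roots satisfies
\[
\E\sum f(\sqrt{n\sigma}\lambda_{j_1},\dots,\sqrt{n\sigma}\lambda_{j_k})=\frac1{k!}\int f\rho_k+O(n^{-1/5}).
\]
\end{proposition}

We write $x\lesssim y$ for $x\le n^{C\delta}y$, and $\kappa$ denotes varying positive numbers $\gtrsim1$. The numbers $\eta,\alpha,\gamma,\sigma$ are both $\lesssim1$ and $\gtrsim1$. On the support of $f$ we have $n\sigma|\lambda_j|^2\le C$. Put $\phi(x)=\av{\log(A^*A+x)}-x$ and
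\begin{gather*}
h(\lambda)=n\re\Big[2\av{HA^*B}\lambda+\big(\av{(HA^*B)^2}-b^2/\gamma\big)\lambda^2\Big],\qquad
\Theta=e^{nm\phi(\eta^2)-\sum_jh(\lambda_j)},\\
\hat S=\eta\sqrt{n/\sigma}\,S,\quad\hat R=n\eta R,\quad\hat T=\sqrt{n\sigma}\,T,\quad\hat K_j=(\sigma/\eta)K_j .
\end{gather*}
The variables with hats will be those of (\ref{formula}). Let first $\varepsilon=\pm1$, so that $\tilde H=\bar H$.

\paragraph{The integral over $V$.}
After a unitary change of basis, $T$ is upper triangular. We linearise $\frac n2\|V^\top AV-R\|_F^2$ with a Gaussian $Y\in\cS_m$. Write $Y=y+\varepsilon y^\top$ with $y$ upper triangular (strictly so if $\varepsilon=-1$). On the support of $\nu$ we have $V^\top AV-R=V^\top(AV-BVT)$, and therefore
\begin{gather*}
\nu(dV)=e^{nm\eta^2}n^D\int dY\,(n/\pi)^{mn}e^{-nq(V)}\delta(V^*V-1)\,\delta(V^\top BV-S)\,dV,\\
q(V)=\|AV-BVT-\bar Vy\|_F^2+\sum_j(\eta^2+|y_{jj}|^2)\|v_j\|^2 .
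\end{gather*}
Here $v_j$ are the columns of $V$. Let $\varrho_j^2=\sum_{i<l\le j}|T_{il}|^2+\sum_{i\le l\le j}|y_{il}|^2$ and $\varrho=\varrho_m$. We claim that
\begin{equation}\label{global}
e^{nm\eta^2}(n/\pi)^{mn}\int e^{-nq}dV\le C\,\Theta^{-1}(1+\varrho^2)^{-\kappa n}.
\end{equation}

Let $q_j$ be the contribution of the first $j$ columns to $q$. It depends only on $v_1,\dots,v_j$ and has norm $\lesssim1+\varrho_j^2$. The $j$th column of $AV-BVT-\bar Vy$ is
\[
(A-\lambda_jB)v_j-y_{jj}\bar v_j-e_j,\qquad e_j=\sum_{i<j}(T_{ij}Bv_i+y_{ij}\bar v_i).
\]
Let $a_i$ be the singular values of $A-\lambda_jB$. By Takagi's factorisation, the real-linear map acting here on $v_j$ has singular values $\big|a_i\pm|y_{jj}|\big|$. (For $\varepsilon=-1$ we have $y_{jj}=0$.) Hence
\[
\Big(\frac n\pi\Big)^n\!\int e^{-nq_j}dv_j\le\prod_i\big[(a_i^2+\eta^2)^2+4\eta^2|y_{jj}|^2+4|y_{jj}|^4\big]^{-1/2}e^{-nq_{j-1}-n\kappa\|e_j\|^2}.
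\]
Linear and antilinear maps are orthogonal for the Hilbert--Schmidt product. Comparing Hilbert--Schmidt and operator norms, we see that $(v_i)_{i<j}\mapsto e_j$ has $\kappa n$ squared singular values of size at least $\kappa\sum_{i<j}(|T_{ij}|^2+|y_{ij}|^2)$. So passing from $q_{j-1}$ to $q_j$ multiplies the normalised integral by at most
\[
\prod_i(a_i^2+\eta^2)^{-1}\Big(\frac{1+\varrho_j^2}{1+\varrho_{j-1}^2}\Big)^{-\kappa n}.
\]
Expansion to second order in $\lambda_j$ gives $\sum_i\log(a_i^2+\eta^2)=n\phi(\eta^2)+n\eta^2-h(\lambda_j)+O(1)$. This proves (\ref{global}).

Next consider
\begin{gather*}
\xi_1=\sqrt n(V^*V-1),\qquad\xi_2=\sqrt nV^\top BV,\qquad\xi_3=\sqrt nV^\top AV,\\
\xi_4=\sqrt n(V^*A^*BV-\av{HA^*B}).
\end{gather*}
Pair $(V^*V,V^\top BV)$ with a Fourier variable $\theta$. By the same comparison of norms, the resulting quadratic form has $\kappa n$ eigenvalues of modulus $\gtrsim|\theta|$. Under the Gaussian probability proportional to $e^{-nq}$, the characteristic function of $(\xi_1,\xi_2)$ is thus bounded by
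\begin{equation}\label{cf}
\big(1+\kappa|\theta|^2n^{-1}(1+\varrho^2)^{-2}\big)^{-\kappa n}.
\end{equation}
Their density is therefore $\lesssim(1+\varrho)^C$. Call a part of $\nu$ negligible if its mass is $O(\Theta^{-1}n^{-l}(1+\|T\|)^{-l})$ for every $l$. By (\ref{global}), everything outside a region $\varrho\lesssim n^{-1/2}$ is negligible.

Inside that region the form $q$ differs by $\lesssim n^{-1/2}$ from its value at $T=y=0$, for which the $v_j$ are independent with covariance $H/n$. The density bound persists if we tilt by $e^{\pm\kappa\sqrt n\,q'(V)}$, with $q'$ a real quadratic form of norm $\lesssim1$. Chebyshev's inequality then shows that, up to a negligible part, $\|\hat S\|\lesssim1$ and
\begin{equation}\label{good}
V^*NV=\av{NH}+O(n^{-1/3}),\qquad V^\top NV=O(n^{-1/3})
\end{equation}
for any given finite list of matrices $N$ of norm $\lesssim1$.

By (\ref{cf}), only $|\theta|\lesssim1$ matters in the Fourier inversion. There we expand the logarithm of the Gaussian determinant to second order, with error $\lesssim n^{-1/2}$. This amounts to treating the $\xi$'s as jointly Gaussian and replacing $-n(q-q|_{T=y=0})$ by
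\[
2n\re(\av{HA^*B}\tr T)+\sqrt n\re\tr(2\xi_4T+Y^*\xi_3)-n\av{BHB^*}\|T\|_F^2-\tfrac n2\|Y\|_F^2 .
\]
The pair $(\xi_1,\xi_4)$ is uncorrelated with the circular pair $(\xi_2,\xi_3)$. Wick's rule gives
\begin{gather*}
\E|\xi_{1,ij}|^2=\gamma,\qquad\E\,\xi_{4,ij}\xi_{1,ji}=b,\\
\E|\xi_{4,ij}|^2=\av{BHB^*}-\alpha,\qquad\E\,\xi_{4,ij}\xi_{4,ji}=\av{(HA^*B)^2},\\
\E|\xi_{2,ij}|^2=\alpha/\eta^2,\qquad\E\,\xi_{2,ij}\bar\xi_{3,ij}=b,\qquad\E|\xi_{3,ij}|^2=1-\eta^2\gamma,
\end{gather*}
with the last line multiplied by $1+\varepsilon$ when $i=j$. Conditioning on $\xi_1=0$ turns the terms with $T$ into $\exp(\sum h(\lambda_j)-n\sigma\|T\|_F^2)$. The terms with $Y$ give $\exp(-\frac n2\eta^2\gamma\|Y\|_F^2)$ and shift the mean of $\xi_2$ to $\sqrt n\,bY$. After integration over $Y$, the variance of $\xi_2$ is $\sigma/\eta^2$. By (\ref{global}) the errors are additive on the scale $\Theta^{-1}$. So for $\|\hat S\|,\|\hat T\|\lesssim1$,
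\begin{equation}\label{boson}
\int\nu=2^{-m/2}\Big(\frac n{\pi\gamma}\Big)^{m^2/2}\Big(\frac n{\gamma\sigma}\Big)^D\Theta^{-1}\Big[e^{-\frac12\|\hat S\|_F^2-\|\hat T\|_F^2}+O(n^{-1/3})\Big].
\end{equation}

\paragraph{The integral over $Q$.}
By (\ref{W}) we may treat the $\hat K_j$ as free variables of norm at most one. Put $\Lambda=\diag(\lambda_j)\otimes1_2$, $Z=\sqrt{n\sigma}\Lambda$, $\Delta=QQ^*-\eta^2$ and
\[
\cM_0=\begin{pmatrix}1\otimes A&Q\otimes1\\-Q^*\otimes1&1\otimes A^*\end{pmatrix},\qquad
\cM=\cM_0-\diag(\Lambda\otimes B,\Lambda^*\otimes B^*).
\]
The matrix defining $P(Q;C_j)$ arises from $\cM$ by a perturbation of bounded rank and a compression of bounded codimension.

If $a_i$ and $q_l$ are the singular values of $A$ and $Q$, those of $\cM_0$ are $(a_i^2+q_l^2)^{1/2}$, each twice. Also $\|\cM-\cM_0\|\le n^{-1/3}$. With $x_l=q_l^2+3n^{-1/3}(n^\delta+q_l)$, interlacing gives
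\[
e^{-n\|Q\|_F^2/2}|P|\le\exp\Big[\frac n2\sum_l\phi(x_l)+n^{2/3+C\delta}(1+\|Q\|)\Big].
\]
The function $\phi$ is concave, $\phi'(\eta^2)=0$, and $\phi(x)\le\phi(\eta^2)-\kappa\min(|x-\eta^2|,|x-\eta^2|^2)$. Hence the region $\|\Delta\|\ge n^{-1/10}$ contributes $O(\Theta n^{-l})$ for every $l$.

In the remaining region write $Q=(\eta^2+\Delta)^{1/2}U$ with $U\in\mathbb U$. Omitting tensor signs,
\[
\cM_0^{-1}=\begin{pmatrix}A^*(AA^*+QQ^*)^{-1}&-Q(A^*A+Q^*Q)^{-1}\\Q^*(AA^*+QQ^*)^{-1}&A(A^*A+Q^*Q)^{-1}\end{pmatrix}.
\]
Expanding to second order in $(\Delta,\Lambda)$ and completing the square, we find
\begin{equation}\label{laplace}
\log\frac{e^{-n\|Q\|_F^2/2}\det\cM^{1/2}}{\Theta}=-\frac{n\gamma}4\tr\Big(\Delta-\frac{b\Lambda+\bar b\,U\Lambda^*U^*}\gamma\Big)^2+\frac12\tr ZUZ^*U^*,
\end{equation}
with error $\lesssim n(\|\Delta\|+n^{-1/2})^3$.

Let $w_1=\bar V$, $w_2=BV$, $K=\bigoplus1_2\otimes K_j$ and $r_{ab}=\diag(\bar w_a,w_a)^*\cM^{-1}\diag(w_b,\bar w_b)$. Jacobi's identity for complementary minors gives
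\[
P^2=\det\cM\cdot\det r_{11}\cdot\det\big[1-\varepsilon\diag(K,K^*)(r_{22}-r_{21}r_{11}^{-1}r_{12})\big].
\]
The product of the last two factors is a polynomial in the $r_{ab}$, so it is $\lesssim1$. Thus only $\|\Delta\|\lesssim n^{-1/2}$ matters, and $\mathcal D\le n^C\Theta\,\mathcal W(\hat K)$ for every $V$.

For $V$ obeying (\ref{good}), put $\mathcal J=\left(\begin{smallmatrix}0&-U\\U^*&0\end{smallmatrix}\right)\otimes1_m$. Up to errors $\lesssim n^{-1/3}$,
\[
r_{11}=\eta\gamma\mathcal J,\quad r_{22}=(\alpha/\eta)\mathcal J,\quad r_{12}=\diag(b,\varepsilon\bar b),\quad r_{21}=\diag(\varepsilon b,\bar b).
\]
Hence $r_{22}-r_{21}r_{11}^{-1}r_{12}=(\sigma/\eta)\mathcal J$, and
\[
P(Q;C_j)=\det\cM^{1/2}(\eta\gamma)^{2m^2}\big[P(U;\hat K_j)+O(n^{-1/3+C\delta})\big].
\]
In taking the root we used that two polynomials of bounded degree with close squares are close up to one sign. This sign is $+$: both sides are positive at $K=\Lambda=0$, and at $K=0$ neither vanishes as $\Lambda$ is switched on.

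The shift in (\ref{laplace}) is $O((n\gamma)^{-1/2})$ and lies in the complexification of the space of $\Delta$. It therefore does not change the Gaussian integral, which is $(4\pi/n\gamma)^{m(2m-\varepsilon)/2}$. To leading order, the volume element of $\mathcal Q$ is $\eta^{m(2m+\varepsilon)}(2\eta)^{-m(2m-\varepsilon)}\operatorname{vol}(\mathbb U)\,d\Delta\,dU$, where in the Frobenius metric
\[
\operatorname{vol}(\mathbb U)=2^{2m^2+m/2}\pi^{m^2+m(1+\varepsilon)/2}\Big/\prod_{j\le m}(2j-d)! .
\]
We obtain
\begin{equation}\label{fermion}
\mathcal D=\frac{(2\pi)^{m/2}}{\prod_{j\le m}(2j-d)!}(n\gamma)^{D+m^2/2}\eta^{4D}\,\Theta\big[\mathcal F+O(n^{-1/4}\mathcal W(\hat K))\big].
\end{equation}

Insert (\ref{boson}), (\ref{fermion}) and $dS\,dR=(\sigma/n^3\eta^4)^Dd\hat S\,d\hat R$ into (\ref{KR}). The factors $\Theta$ and all powers of $n,\eta,\gamma,\sigma$ cancel, leaving (\ref{formula}). The errors and the negligible parts are summed by (\ref{int}), since $\nu=0$ when $\|S\|>\|B\|$.

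\paragraph{The case $\varepsilon=0$.}
This is the calculation of \cite{MO}, under our hypotheses. Let $V'_\perp$ be an orthonormal basis of the complement of the range of $BV$. Invariance reads $V_\perp'^*MV=0$, and $T$ is an arbitrary $k\times k$ matrix. In place of (\ref{KR}) we get
\[
c_k\int dT\,f\int\nu(dV)\det(V^*B^*BV)^k\,\mathcal D,\qquad C_j=V_\perp'^*(A-\lambda_jB)V_\perp,
\]
where the factors containing $R$ and $S$ are deleted from $\nu$. The first step applies with $y=0$ and without $\xi_2,\xi_3$. It gives (\ref{boson}) with $D=0$ and no $\hat S$.

In (\ref{dual}), $Q$ is now a complex Gaussian $k\times k$ matrix with variance $1/n$, and $P$ is the determinant in (\ref{P}) itself, with $C=\bigoplus C_j$. Equation (\ref{laplace}) holds for $e^{-n\|Q\|_F^2}\det\cM$, with $\Lambda=\diag(\lambda_j)$ and the right side doubled. Jacobi's identity gives $\det(V^*B^*BV)^kP=\det\cM\,\det r$, where
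\[
r=\diag(V,BV)^*\cM^{-1}\diag(BV,V)\approx\begin{pmatrix}b&-\eta\gamma U\\(\alpha/\eta)U^*&\bar b\end{pmatrix}\otimes1_k,
\]
with the same errors as before. So $\det r\approx(\gamma\sigma)^{k^2}$. Since $dQ=c_k^{-1}d\Delta\,dU$, the result is
\[
\pi^{-k^2}\int d\hat T\,f\,e^{-\|\hat T\|_F^2}\int_{U(k)}e^{\tr ZUZ^*U^*}dU .
\]
Ginibre's eigenvalue density and the Harish-Chandra--Itzykson--Zuber integral turn this into (\ref{gin}). The proposition is proved.

\section{The Gaussian pencil and duality with the circular ensembles}

In this section $B$ is an independent copy of $G$. It satisfies the hypotheses of Proposition \ref{pencil} outside an event of exponentially small probability.

\paragraph{The limiting processes.}
Take $A=0$, so that $\eta=1$ and $\sigma\to1$. We show that the number $\mathsf N$ of roots in $|\lambda|\le r/\sqrt n$ satisfies $\E\,2^{\mathsf N}\le C_r$. It follows that the $\rho_k$ are the correlation functions of a unique point process $\Xi^\varepsilon$, whose linear statistics are determined by their moments. For $\varepsilon=0$ this conclusion is classical, so let $\varepsilon=\pm1$, $\beta=d^2$, $N=n/d$.

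The squared singular values of $G$ are $2\mu_i/(dn)$, $i\le N$, where $\mu$ has density proportional to $\prod e^{-\mu_i}\prod|\mu_i-\mu_j|^\beta$. Put $F(\lambda)=\mathcal Z(G-\lambda B)/\mathcal Z(G)$. Bring $G$ to normal form and expand in principal minors or Pfaffians of $B$, which are orthogonal. With $e_l$ the elementary symmetric functions,
\[
\E_B|F|^2=\sum_lN_l\,(d|\lambda|^2/2)^le_l(1/\mu),
\]
where $N_l$ is $(l+1)!$ or $(2l-1)!!$, and is at most $2^ll!$.

The variable $N\mu_{\min}$ is standard exponential. It is independent of the nonzero differences $x_i=\mu_i-\mu_{\min}$, which form the Laguerre ensemble with weight $x^\beta e^{-x}$. Aomoto's integral \cite{Mehta} gives $\E(x_1\cdots x_l)^{-1}=(2/\beta)^l/(l+1)!$. Moreover $e_l(1/\mu)\le e_l(1/x)+\mu_{\min}^{-1}e_{l-1}(1/x)$. So on $|\lambda|=2r/\sqrt n$,
\[
\E\big(|F|^2\mid\mu_{\min}\big)\le C_r\big(1+1/(N\mu_{\min})\big),\qquad\text{whence}\quad\E|F|\le C_r .
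\]
By Jensen's formula, $2^{\mathsf N}$ is at most the mean of $|F|$ on this circle. This proves the claim.

\paragraph{The three processes differ.}
We use the duality found by replicas in \cite{CXLR}, which for this pencil holds at finite $N$. Let $\varrho$ be the correlation coefficient of $G-\lambda B$ and $G-\lambda'B$. Then
\begin{equation}\label{cov}
\operatorname{Cov}\big(\log|\mathcal Z(G-\lambda B)|^2,\log|\mathcal Z(G-\lambda'B)|^2\big)=\sum_{j\ge1}\frac{|\varrho|^{2j}}{j^2}\,\E|\tr U^j|^2,
\end{equation}
where the $N$ eigenvalues of $U$ follow the circular $\beta$ ensemble.

Indeed, by Mehler's formula the coefficient of $|\varrho|^{2j}$ is the squared norm of the degree $j$ component of $\sum\log\mu_i$ in orthogonal polynomials of $\mu$. The $\mu_i$ are also the eigenvalues of a positive real or quaternion matrix $x$ with density proportional to $e^{-\tr x}$. Put
\[
\psi_w(x)=\det(1-w)^{-q}e^{-\tr xw(1-w)^{-1}},\qquad q=1+\beta(N-1)/2 .
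\]
Then $\E\,\psi_w\overline{\psi_{w'}}=\det(1-w\bar w')^{-q}$, which is Hua's Szeg\H o kernel for the circular ensemble. So $F\mapsto\E F\psi_w$ is an isometry onto the Hardy space, taking degree $j$ components to homogeneous polynomials of degree $j$ \cite{FK}. It sends $\log\det x$ to $\log\det(1-w)$ plus a constant. This proves (\ref{cov}).

Let $K_\beta(\tau)$ be the form factor, the limit of $N^{-1}\E|\tr U^j|^2$ as $j/N\to\tau$. Put $\lambda=\zeta/\sqrt n$, $\lambda'=\zeta'/\sqrt n$ and $s=|\zeta-\zeta'|^2/d$. By the explicit finite $N$ form factors \cite{Haake}, the variance minus the covariance in (\ref{cov}) tends locally uniformly to $\int_0^\infty K_\beta(\tau)\tau^{-2}(1-e^{-s\tau})d\tau$. Applying the Laplacian in both variables gives, for $\zeta\ne\zeta'$,
\[
(\pi d)^2\rho_2-1=\partial_s^2\Big[s^2\int_0^\infty K_\beta(\tau)e^{-s\tau}d\tau\Big].
\]
Now $K_1=2\tau-2\tau^2+\cdots$ and $K_4=\tau/2+\tau^2/4+\cdots$. So for large $s$ the right side is asymptotic to $-8s^{-3}$ if $\varepsilon=1$ and to $s^{-3}$ if $\varepsilon=-1$. For $\varepsilon=0$ the left side is $-e^{-s}$. The three processes are thus distinct, even up to scale.

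\paragraph{The least singular value.}
For $A$ as in Proposition \ref{pencil},
\begin{equation}\label{lsv}
\mathbb P\big(s_{\min}(A+G)\le x\big)\le C(n^2\eta^2x^2+n^{-1/5}).
\end{equation}
To see this, bring $M=A+G$ to normal form. This preserves the law of $B$. Let $\mathsf b$ be the entry of $B$ in the position of $s=s_{\min}$; its density is at most $n/\pi$. Then $\mathcal Z(M-\lambda B)=(s-\lambda\mathsf b)p_1(\lambda)+\lambda^2p_2(\lambda)$, where $p_1,p_2$ do not involve $\mathsf b$ and $p_1(0)\ne0$.

If there is no root in $|\lambda|<r$, then $\mathsf b$ lies in the compact set $\mathcal O$ of values omitted there by $\varphi=s/\lambda+\lambda p_2/p_1$. Following Ahlfors and Beurling, consider $\int_{\mathcal O}d^2w/(\varphi(\lambda)-w)$. This function is holomorphic in the disc and bounded by $2\sqrt{\pi|\mathcal O|}$, and its derivative at $0$ is $|\mathcal O|/s$. Hence $|\mathcal O|\le4\pi s^2/r^2$.

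So if $s\le x$, there is a root in $|\lambda|<4\sqrt n\,x$ with conditional probability at least $3/4$. By Proposition \ref{pencil} with $k=1$, such a root exists with probability at most $C(n^2x^2\E\sigma+n^{-1/5})$. Finally $\av H=\av{\tilde H}=1$ gives $\E\sigma=\eta^2(1+o(1))$. This proves (\ref{lsv}).

\section{Resolvents at points related by a symmetry}

We return to a general $\Gamma$. An event is overwhelming if it fails with probability $O(n^{-l})$ for all $l$. We write $x\prec y$ if $|x|\le n^\vartheta y$ is overwhelming for each $\vartheta>0$. Such bounds hold simultaneously in continuous parameters by the usual grid argument. We use standard large deviation bounds for quadratic forms, and the overwhelming bound $\|X\|\le C$ \cite{EY}. Put
\[
W=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\quad\mathbf z=\begin{pmatrix}0&z\\\bar z&0\end{pmatrix},\quad\cH_z=W-\mathbf z,\quad\cG_z=(\cH_z-iy)^{-1},
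\]
and $E_\pm=\diag(1,\pm1)$. Conjugation by $E_-$ sends $\cG$ to $-\cG^*$, and $\av{\cG E_-}=0$.

Let $\Gamma_+$ be the subgroup of symmetries of types $X$ and $X^*$. A symmetry acts on $W$ by $\hat g(W)=\hat uW\hat u^*$ if $g\in\Gamma_+$, and by $\hat uW^\top\hat u^*$ otherwise. Here $\hat u=\hat u_g$ is block diagonal or antidiagonal, with blocks $\omega u$ and $u$. We say that $X$ has {\it weights} $c_g$ if $\E\,q(X,X)=\sum_gc_g\E\,q(G_0,gG_0)$ for all real bilinear forms $q$ in the off-diagonal blocks. A Wigner matrix of class $\Gamma$ has all weights equal to one. For $W_0$ built from $G_0$,
\begin{equation}\label{wick}
\E\,W_0N\hat g(W_0)=\begin{cases}\sum_\pm\pm\av{N\hat uE_\pm}E_\pm\hat u^*,&g\in\Gamma_+,\\[2pt]
\frac1{2n}\sum_\pm\pm E_\pm\hat u^\top N^\top E_\pm\hat u^*,&g\notin\Gamma_+.\end{cases}
\end{equation}

\begin{lemma}\label{local}
Let $X$ have independent centred pairs of blocks, with the moment bounds above and weights $c_g=1+o(1)$. Define $v>0$, $w$ and $\sm$ by
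\[
w=y+c_1v,\qquad v=w/(|z|^2+w^2),\qquad\sm=-(\mathbf z+iw)^{-1}.
\]
For $z$ in a small fixed neighbourhood of $z_0$ and $n^{-1+\vartheta}\le y\le2$, the diagonal $2p\times2p$ blocks of $\cG_z$ satisfy $\cG_{ii}-\sm\prec(ny)^{-1/2}$.
\end{lemma}

\noindent{\it Proof.}
Since $|z_0|<1$, we have $v\asymp1$ for bounded $y$. We first record a stability property. Let $\sm_1,\sm_2$ belong to points $z_1,z_2$ near two {\it different} points of the orbit of $z_0$. We allow $\sm_j$ to be replaced by $\sm_j^*$, which changes the sign of $w_j$. For $c=1+o(1)$, consider the map
\begin{equation}\label{stab}
x\mapsto x-c\sum_\pm\pm\av{\sm_1x\,\sm_2E_\pm}E_\pm
\end{equation}
on diagonal $2\times2$ matrices. Its determinant is $|1-a\bar z_1z_2|^2-a^2w_1^2w_2^2$, where $a=c\prod_j(|z_j|^2+w_j^2)^{-1}$. From $|z_j|^2+w_j^2\ge c_1$ we get $a(|z_1z_2|+|w_1w_2|)\le1+o(1)$. So the determinant is at least $2a(|z_1z_2|-\re\bar z_1z_2)-o(1)$, and (\ref{stab}) has a bounded inverse. For large $y$ it is close to the identity.

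For $g\in\Gamma_+$ put $x_g=\sum_\pm\pm\av{\cG\hat u_gE_\pm}E_\pm$, so that $x_1=\av\cG$. Let $\theta=|x_1-iv|+\sum_{g\ne1}\|x_g\|$. While $\theta$ is small, Schur's formula and the large deviation bounds give
\[
\cG_{ii}^{-1}=\sm^{-1}-c_1(x_1-iv)-\sum_{1\ne g\in\Gamma_+}c_gx_g\hat u_g^*+O_\prec\big((ny)^{-1/2}\big).
\]
Elements outside $\Gamma_+$ do not contribute to $\E\,W_{ij}NW_{ji}$ for $i\ne j$. We invert to first order and average over $i$. By (ii), the linearised equations for different $g$ decouple. For $g=1$ the coefficient is $1-c_1\av{\sm^2}=y/w+2c_1v^2\ge c$. For $g\ne1$ it is the map (\ref{stab}) at $z$ and $g^{-1}z$. Hence $\theta\le C\theta^2+O_\prec((ny)^{-1/2})$. For large constant $y$, $\theta$ is small deterministically. Continuity in $y$ completes the proof. \hfill$\square$

\medskip
Since $\|\cH_z\|\le C$, for $y\le1$ we have
\begin{equation}\label{dyadic}
|\cG(iy)|\le C\sum_{l\ge0,\ 2^ly\le1}\im\cG(i2^ly).
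\end{equation}
By the lemma, the spectral measure of $\cH_z$ at any basis vector gives mass at most $Cy$ to $[-y,y]$ when $y\ge n^{-1+\vartheta}$. Consequently, for all $y>0$, and with $s_j$ the singular values of $X-z$,
\begin{equation}\label{apriori}
\max_{a,b}|\cG_{ab}|+\av{|\cG|}\prec1+\frac1{ny},\qquad\sum_js_j^{-2}\prec s_{\min}^{-2}+n^2 .
\end{equation}

Now let $X'$ be a Wigner matrix of class $\Gamma$, let $t=n^{-\delta}$ with $\delta$ small, and put
\begin{equation}\label{Xr}
X^{(r)}=\sqrt{1-t}\,X'+\sqrt{t-r}\,G^\Gamma+\sqrt r\,G^{\Gamma_0},\qquad0\le r\le t,
\end{equation}
with independent terms. The last term breaks every symmetry outside $\Gamma_0$.

\begin{lemma}\label{overlap}
There is a constant $C$, independent of $\delta$, such that for $X^{(r)}$, for $z_1,z_2$ near $z_0$ and for $y_1,y_2\in[n^{-1-\delta},n^{-1}]$,
\begin{align*}
\av{|\cG_{z_1}|\;\hat g(|\cG_{z_2}|)}&\prec n^{C\delta}&&(g\notin\Gamma_0),\\
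\av{\cG_{z_1}\hat u_gE_\pm}&\prec n^{-1/2+C\delta}&&(1\ne g\in\Gamma_+).
\end{align*}
\end{lemma}

\noindent{\it Proof.}
We use a flow along characteristics, as in the two-resolvent laws of \cite{CES,CEX}. The new feature is that symmetries couple the quantities to be estimated to others of size $1/y$.

Fix $g_*\in\Gamma$. Let $\cG_1=\cG_{z_1}(\pm iy_1)$ and $\cG_2=\hat g_*(\cG_{z_2}(\pm iy_2))$, with any signs. Let $E,E'$ run over the orthonormal family $\hat u_gE_\pm$, $g\in\Gamma_+$, which is closed under adjoints up to phases. Put
\[
F_{EE'}=\av{\cG_1E\cG_2E'^*},\qquad\Lambda_E=\av{|\cG_1|E|\cG_2|E^*}.
\]
Call $\hat u_gE_\pm$ {\it near} if $gg_*z_0=z_0$, and {\it far} otherwise. At most one $g\in\Gamma_+$ is near. This splits $F$ into blocks $F_{\rm ff},F_{\rm fn},F_{\rm nf},F_{\rm nn}$.

Write $X^{(r)}$ as the value at time $t$ of $\sqrt{1-t}X'+\mathcal B(\tau)$. Here $\mathcal B$ is a Brownian motion whose weights per unit time are $1$ on $\Gamma_0$ and $1-r/t$ elsewhere. Let $y_0=n^{-1+C_1\delta}$, with $C_1$ large. For terminal values $y_j(t)\in[y_0,1]$ let
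\[
y_j(\tau)=y_j(t)+(t-\tau)v_j,
\]
with $v_j$ as in Lemma \ref{local} at time $t$. Then $w_j$, $v_j$ and $\sm_j$ are constant in $\tau$, and that lemma applies at all times.

{\it Initial values.} At $\tau=0$ we have $y_j\ge ct$, so $\|\cG_j\|\lesssim1$. Changing one pair of blocks changes $F$ by $\prec n^{-3/2+C\delta}$. By Burkholder's inequality, $F-\E F\prec n^{-1/2+C\delta}$. Insert $\cG_1=\sm_1-\sm_1(W\pm ic_1v_1)\cG_1$ into $F$ and expand in cumulants to second order. The remainder is $\lesssim n^{-1/2}$. By (\ref{wick}) and Lemma \ref{local},
\[
F(1-\mathsf cF^0)=F^0+O_\prec(n^{-1/2+C\delta}),\qquad F^0_{EE'}=\av{\sm_1E\sm_2E'^*},
\]
where $\mathsf c$ is diagonal with entries $\pm(1-t)$. By (ii), $F^0$ is block diagonal in $g$. The far blocks of $1-\mathsf cF^0$ are equivalent to (\ref{stab}). Hence $\|F_{\rm ff}(0)\|\le C_0$ and $F_{\rm nf}(0)\prec n^{-1/2+C\delta}$. Complex conjugation gives the same bound for $F_{\rm fn}(0)$.

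{\it The flow.} It\^o's formula, (\ref{wick}) and Lemma \ref{local} give
\[
d\cG_j=-\cG_j\,d\cH_j\,\cG_j+\cG_j\mathcal A_j\cG_j\,d\tau,\qquad\|\mathcal A_j\|\prec(ny_j)^{-1/2}.
\]
The part of the covariation of $\cG_1$ and $\cG_2$ given by the first line of (\ref{wick}) is quadratic in $F$. Thus
\begin{equation}\label{riccati}
dF=F\mathsf c'F\,d\tau+d\mathcal R,
\end{equation}
with $\mathsf c'$ diagonal and $\|\mathsf c'\|\le1$. Put $\Lambda=(\Lambda_E\Lambda_{E'})^{1/2}$. By Cauchy--Schwarz, the normalised trace norm of $\cG_1E\cG_2E'^*\cG_1$ is at most $\Lambda/y_1$, and similarly with the indices exchanged. So $d\mathcal R_{EE'}$ consists of
\begin{itemize}
\item drifts from $\mathcal A_j$, which are $\prec\Lambda n^{-1/2}y_j^{-3/2}$;
\item martingales with quadratic variation rates at most $C\Lambda^2/(ny_j^2)$;
\item drifts from the second line of (\ref{wick}). These are at most $C/n$ times the product of the normalised Hilbert--Schmidt norms of $\cG_1E\cG_2$ and $\cG_2E'^*\cG_1$, hence at most $C\Lambda/(ny_1y_2)$.
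\end{itemize}

Stop the flow when $\|F_{\rm ff}\|$ reaches $C_0+2$ for some pair of characteristics and signs. Until then (\ref{dyadic}) gives $\Lambda_E\prec1$ for far $E$. For near $E$, (\ref{apriori}) gives $\Lambda_E\prec1/\max(y_1,y_2)$. We integrate using $-\dot y_j\asymp1$ and the Burkholder--Davis--Gundy inequality:
\[
\mathcal R_{\rm ff}\prec(ny_0)^{-1/2},\qquad\mathcal R_{\rm fn},\ \mathcal R_{\rm nf}\prec(ny_1y_2)^{-1/2}.
\]

To bound $F_{\rm nn}$, use the basis $\hat u(E_+\pm E_-)/\sqrt2$. Cauchy--Schwarz and the identity $\cG\cG^*=|\im\cG|/y$ bound all row and column sums, which gives
\[
\|F_{\rm nn}\|\le\prod_j\Big(\frac{|\av{\cG_j}|}{y_j}\Big)^{1/2}\le\frac12\sum_j\frac{v_j+O_\prec((ny_j)^{-1/2})}{y_j}.
\]
Equation (\ref{riccati}) is linear in $F_{\rm fn}$, with coefficients $F_{\rm ff}$ and $F_{\rm nn}$. Since $v_j=-\dot y_j$, the growth factor between times $\tau'<\tau$ is at most $C[y_1y_2(\tau')/y_1y_2(\tau)]^{1/2}$. This is exactly the growth of the bound on $\mathcal R_{\rm fn}$. Gronwall's inequality therefore loses only a logarithm:
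\begin{equation}\label{mixed}
F_{\rm fn},\ F_{\rm nf}\prec n^{C\delta}(ny_1y_2)^{-1/2},
\end{equation}
with $C$ independent of $C_1$. Inserting this in the far block of (\ref{riccati}),
\[
\|F_{\rm ff}\|\le C_0+t(C_0+2)^2+O_\prec\big(n^{2C\delta}(ny_0)^{-1}+(ny_0)^{-1/2}\big)\le C_0+1
\]
for $C_1>2C$. So with overwhelming probability the flow is not stopped. At time $t$ we have (\ref{mixed}), and $\Lambda_E\prec1$ for far $E$, for all $y_j\in[y_0,1]$.

{\it Smaller $y$.} If $g_*\notin\Gamma_0$, then $E=1$ is far. The first assertion follows from $|\cG(iy)|\le(y_0/y)|\cG(iy_0)|$.

For the second take $g_*=1$ and $z_1=z_2$. Then $1$ is near and $E=\hat u_gE_\pm$ is far. By (\ref{mixed}), $\partial_y\av{\cG E}=i\av{\cG^2E}\prec n^{-1/2+C\delta}/y$ on $[y_0,1]$. At $y=1$, Lemma \ref{local} and (ii) give $\av{\cG E}\prec n^{-1/2}$. This proves the bound at $y_0$. For $y<y_0$ write $\cG_0=\cG(iy_0)$ and
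\[
\cG=\cG_0+i(y-y_0)\cG_0^2-(y-y_0)^2\cG_0\cG\cG_0 .
\]
The second term is covered by (\ref{mixed}). The third contributes at most
\[
y_0^2\av{|\cG|^2}^{1/2}\av{|\cG_0E\cG_0|^2}^{1/2}\prec y_0^{3/2}/y\le n^{-1/2+C\delta}.
\]
\hfill$\square$

\section{Breaking the symmetries: proof of the theorem}

Let $X$ be as in Theorem \ref{main}. Define $X'$ by $X'_{ij}=(1-t)^{-3/2}\chi_{ij}X_{ij}$, where $\chi_{ij}=\chi_{ji}$ are independent Bernoulli variables with mean $(1-t)^3$. This is a Wigner matrix of class $\Gamma$. Form $X^{(r)}$ as in (\ref{Xr}). The off-diagonal pairs of blocks of $\sqrt nX$ and $\sqrt nX^{(0)}$ have equal moments up to order three. Their fourth moments differ by $O(t)$, as do the second moments of the diagonal blocks.

Put $\ell_y(z)=\log\det((X-z)^*(X-z)+y^2)$, a subharmonic function of $z$. In the variable $\zeta=\sqrt n(z-z_0)$, the Laplacian of $\ell_0$ is $4\pi d\,\Xi_n$.

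\paragraph{Comparison of regularised determinants.}
Let $a=\delta/30$ and
\[
\Phi(X)=\varphi\Big(\int\ell_y(z)\,d\mu(z,y)\Big).
\]
Here $\varphi$ is bounded with five bounded derivatives, and $\mu$ is a signed measure of bounded variation, supported on $|\zeta|\le C$, $n^{-1-3a}\le y\le n^{-1}$.

We first use the four moment method \cite{TV,EY}, replacing the blocks of $X$ by those of $X^{(0)}$ one pair at a time. The bound (\ref{apriori}) applies to each intermediate matrix. By a resolvent expansion it also applies when the current pair is scaled down to zero. So the derivatives of $\Phi$ of order $l\le5$ in that pair are $\prec n^{3al}$. Taylor expansion gives
\[
|\E\Phi(X)-\E\Phi(X^{(0)})|\le n^{o(1)}(tn^{12a}+n^{-1/2+15a})\le n^{-\delta/2}.
\]

Next we break the symmetries. By Gaussian interpolation,
\[
\partial_r\E\Phi(X^{(r)})=-\frac12\sum_{g\notin\Gamma_0}\E\,\Phi''(X^{(r)})[G_0,gG_0],
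\]
with $G_0$ independent of $X^{(r)}$. The first two differentials of $\ell_y$ are $\tr\cG W'$ and $-\tr\cG W'\cG W''$. After averaging over $G_0$ by (\ref{wick}), three kinds of terms remain:
\begin{gather*}
\av{\cG_{z}E_\pm\hat g^{-1}(\cG_{z'})E_\pm},\qquad
2n\av{\cG\hat uE_\pm}\av{\cG E_\pm\hat u^*}\quad(g\in\Gamma_+),\\
\av{\cG E_\pm\hat u^\top\cG^\top E_\pm\hat u^*}\quad(g\notin\Gamma_+).
\end{gather*}
Note that $E_\pm$ commutes with $|\cG|$. By Cauchy--Schwarz, the first term is bounded by $\av{|\cG_z|\hat g^{-1}(|\cG_{z'}|)}$, and the third by the geometric mean of $\av{|\cG|\hat g(|\cG|)}$ and $\av{|\cG|\hat g^{-1}(|\cG|)}$. By Lemma \ref{overlap}, all three terms have expected modulus at most $n^{C_2\delta}$. With $r_0=n^{-(C_2+1)\delta}$ we conclude that
\begin{equation}\label{compare}
|\E\Phi(X)-\E\Phi(X^{(r_0)})|\le Cn^{-\delta/2}.
\end{equation}

\paragraph{The matrix with broken symmetry.}
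Write $X^{(r_0)}=X^\circ+\sqrt{r_0}\,G^{\Gamma_0}$ and condition on $X^\circ$. Let $J=u^*$ for the transposition symmetry, or $J=1$ if there is none. Then $JX^\circ\in\cS_n$, and $JG^{\Gamma_0}$ has the law of $G$. So the eigenvalues of $X^{(r_0)}-z$ are the roots of the pencil with
\[
A=J(X^\circ-z)/\sqrt{r_0},\qquad B=J/\sqrt{r_0}.
\]
Put $\mathcal L(z,y)=n^{-1}\ell_y(z)-y^2/r_0$, with $\ell_y$ formed from $X^\circ$. Differentiation shows that $\av H=1$ is the equation $\mathcal L_y=0$ at $y=\eta\sqrt{r_0}$, and that there
\[
\sigma=\mathcal L_{z\bar z}-|\mathcal L_{zy}|^2/\mathcal L_{yy}.
\]
By Lemma \ref{local}, for $y\asymp r_0$ the gradient of $\mathcal L$ is within $n^{-1/3}$ of that of
\[
\log(|z|^2+w^2)-(w-y)^2/(1-r_0)-y^2/r_0,
\]
an expression which is stationary in $w$. Third derivatives are $\lesssim1$, so the second derivatives agree within $n^{-1/7}$. This deterministic function has its critical point at $y=r_0(1-|z|^2)^{1/2}$. There its second $y$-derivative is asymptotic to $-2/r_0$ and its value is $|z|^2-1$. Its version of $\sigma$ is $\partial\bar\partial$ of that value, namely $1$.

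Thus, with overwhelming probability, $\eta\asymp\sqrt{r_0}$ and $\sigma=1+o(1)$. Proposition \ref{pencil} applies, with a constant multiple of $\delta$. For any given $k$ and small $\delta$, the correlation functions of $X^{(r_0)}$ at $z_0$ of order at most $k$ converge to those of $\Xi^\varepsilon$. Moreover, (\ref{lsv}) gives
\begin{equation}\label{lsv2}
\mathbb P\big(s_{\min}(X^{(r_0)}-z)\le x\big)\le C(n^2x^2+n^{-1/5}).
\end{equation}
No power of $r_0$ is lost here, which is what allows $a$ to be much smaller than $\delta$.

\paragraph{Removing the regularisation.}
Let $y'=n^{-1-2a}$. The difference $\ell_{2y'}-\ell_{y'}$ is at least $\log\frac52$ if $s_{\min}\le y'$. By (\ref{apriori}) it is $o(1)$ if $s_{\min}\ge n^{-1-a}$. So (\ref{compare}) and (\ref{lsv2}) show that, for both $X$ and $X^{(r_0)}$, we have $s_{\min}\ge y'$ with probability $1-O(n^{-c})$. Take $y=n^{-1-3a}$. By (\ref{apriori}), Fubini's theorem and Markov's inequality, with probability tending to one,
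\begin{equation}\label{measure}
0\le\ell_y-\ell_0\le y^2\sum_js_j^{-2}\le n^{-a}
\end{equation}
on any fixed disc in $\zeta$, outside a set of area $n^{-c/2}$. Both $\ell_0$ and $\ell_y$ have $L^1$ norm $O(n\log n)$ on that disc.

\begin{lemma}\label{sub}
Let $h_n,h_n'$ be subharmonic on a disc, with $L^1$ norms at most $n^C$. Suppose that $\Delta h_n'$ has bounded mass, and that $|h_n-h_n'|\le n^{-c}$ outside sets of area $n^{-c}$. Then $h_n-h'_n\to0$ in $L^1_{\rm loc}$.
\end{lemma}

\noindent{\it Proof.}
Let $p_n=(2\pi)^{-1}\log|\cdot|*\Delta h_n'$. These functions are uniformly bounded above on the disc and precompact in $L^1$. The function $\tilde h_n=h_n-h_n'+p_n$ is subharmonic, and it is at most $C$ off the exceptional set. For nested interior discs $D_1\Subset D_2$, the submean inequality gives
\[
\sup_{D_1}\tilde h_n^+\le C+Cn^{-c}\sup_{D_2}\tilde h_n^+ .
\]
It also gives an initial bound $Cn^C$. After boundedly many iterations, $\tilde h_n$ is locally uniformly bounded above. Such a sequence is precompact in $L^1_{\rm loc}$ unless a subsequence tends to $-\infty$ \cite[Theorem 4.1.9]{Hor}. Since $\tilde h_n-p_n\to0$ in measure, that alternative is excluded and the lemma follows. \hfill$\square$

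\medskip
Fix $\delta$ small. For $X^{(r_0)}$, the measures $\Delta\ell_0$ are tight by the case $k=1$ above. By (\ref{measure}) and Lemma \ref{sub}, $\ell_y-\ell_0\to0$ in $L^1_{\rm loc}$, in probability. By (\ref{compare}), the measures $\Delta\ell_y$ of $X$ are then tight too. We apply Lemma \ref{sub} to $X$ with the roles of $\ell_0$ and $\ell_y$ exchanged. Together with (\ref{compare}), this shows that for $f\in C_c^\infty(\mathbb C)$ the variables $\Xi_n(f)$ are tight and have the same subsequential limit laws for $X$ as for $X^{(r_0)}$.

Take such a limit law for $X$; it does not depend on $\delta$. Given $k$, choose $\delta$ so small that the correlation functions of $X^{(r_0)}$ converge up to order $2k$. Then the $k$th moment of the limit law is $\E\,\Xi^\varepsilon(f)^k$. By section 4 these moments determine the law. Hence $\Xi_n(f)\to\Xi^\varepsilon(f)$ in distribution for every $f$, which proves Theorem \ref{main}.

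\section{Conclusions}

At a generic point of the bulk, a non-Hermitian Wigner matrix feels only those symmetries that fix the point. Apart from the identity there is at most one, a transposition of sign $\pm1$. So the 38 classes reduce to exactly three, with correlation functions (\ref{gin}) and (\ref{formula}).

We have not treated unbalanced signatures, or points on the symmetry axes, where further classes appear. Nor have we treated the spectral edge, for which a threefold way is also conjectured \cite{AAKP}. Our approach would need edge versions of Proposition \ref{pencil} and Lemma \ref{overlap} there.

\end{document}
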